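\documentclass{amsart}

\usepackage{amsthm, amssymb, amsmath}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\mR}{\mathbb R}
\newcommand{\mC}{\mathbb C}
\newcommand{\RH}{\mathbb H^2}
\newcommand{\CH}{\mathbb{CH}^2}
\newcommand{\cR}{\mathcal R}
\newcommand{\Isom}{\operatorname{Isom}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{lemma}[Thm]{Lemma}

\begin{document}

\title[Negatively curved 4-manifolds with $\chi<3\sigma$]
{4-dimensional negatively curved manifolds violating the Bogomolov--Miyaoka--Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quotient of a closed complex hyperbolic surface by an antiholomorphic involution carries a smooth Riemannian metric of negative sectional curvature, provided the fixed surface has a wide enough tubular neighborhood. When the fixed surface is nonempty, the resulting closed $4$-manifold $N$ satisfies $\chi(N)<3\sigma(N)$. We also prove that no finite cover of $N$ is homotopy equivalent to a closed Riemannian manifold with nonpositive curvature operator. It follows that in every dimension $\geq 4$ there are homotopy types of closed manifolds which support negative sectional curvature, but not a nonpositive curvature operator.
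\end{abstract}

\maketitle

\section{Introduction}

A closed manifold can be nonpositively curved in several senses. In order of decreasing strength, it may carry a Riemannian metric whose curvature operator $\cR$ is nonpositive, a Riemannian metric whose sectional curvature $K$ is nonpositive, or a locally CAT(0)-metric. Up to dimension three these conditions single out the same manifolds. Davis and Januszkiewicz \cite{DJ} separated the last two conditions in dimensions $\geq 5$. Davis, Januszkiewicz and Lafont \cite{DJL} then separated them in dimension four, already at the level of fundamental groups (see also Stadler \cite{St}).

This leaves the problem of understanding how large the middle class is in dimension four. The known closed negatively curved Riemannian $4$-manifolds come from a short list of constructions, and that list suggests two restrictions. The first is the Bogomolov--Miyaoka--Yau inequality $3|\sigma|\leq \chi$ between the signature and the Euler characteristic. It holds for negatively curved metrics that are K\"ahler or quarter-pinched, and is an equality for complex hyperbolic surfaces. The second is that the homotopy type should support a metric with $\cR\leq 0$. We show that both restrictions fail.

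\vskip 10pt

\noindent {\bf Main Theorem:} For every $\epsilon>0$ there is a closed oriented smooth $4$-manifold $N$ such that:
\begin{enumerate}
\item $N$ has a Riemannian metric with $-5\leq K\leq -1/20$ and $\cR\leq \epsilon$,
\item $\chi(N)<3\sigma(N)$,
\item no finite index subgroup of $\pi_1(N)$ is the fundamental group of a closed Riemannian manifold with $\cR\leq 0$,
\item for every closed manifold $P$, the product $N\times P$ is not homotopy equivalent to a closed Riemannian manifold with $\cR\leq 0$.
\end{enumerate}
For each $\epsilon$, such manifolds occur in infinitely many commensurability classes.

\begin{Cor}\label{cor:all}
For every $n\geq 4$ there is a closed Riemannian $n$-manifold of negative sectional curvature which is not homotopy equivalent to any closed Riemannian manifold with nonpositive curvature operator.
\end{Cor}

Here is a sketch of the argument. We take $N=M/c$, where $M$ is a closed complex hyperbolic surface and $c$ is an antiholomorphic involution with nonempty fixed surface $\Sigma$. The quotient metric has cone angle $\pi$ along $\Sigma$, so it is not even locally CAT(0). In Section 3 we show that it can nevertheless be replaced, inside a wide tube around $\Sigma$, by a smooth negatively curved metric. In Section 4 we find pairs $(M,c)$ containing such tubes, and compute that
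$$3\sigma(N)-\chi(N)=-2\chi(\Sigma)>0.$$
Now suppose that $N$ had a metric with $\cR\leq0$. The projection $M\to N$ would be homotopic to a $c$-invariant harmonic map, and by the Siu--Sampson theorem the complexified tangent bundle of $N$ would pull back to a holomorphic bundle on $M$. A destabilizing subsheaf of this bundle would be both isotropic and real at a point of $\Sigma$, which is absurd. So the bundle is semistable, and Bogomolov's inequality gives $\sigma(N)\leq 0$, a contradiction.

\section{Previously known examples and obstructions.}

We view $\cR$ as a symmetric operator on $2$-vectors, normalized so that $\langle\cR\xi,\xi\rangle$ is the sectional curvature when $\xi$ is a decomposable unit $2$-vector. In this section we review what was known about the two restrictions above, and indicate where our tools come from.

\subsection{Example: pinched manifolds.} Ville \cite{Vi} proved that a closed oriented $4$-manifold with $-4\leq K\leq -1$ satisfies $3|\sigma|\leq\chi$. This covers the real and complex hyperbolic manifolds. It also covers the almost hyperbolic examples of Gromov and Thurston \cite{GT} and of Ontaneda \cite{On}; the latter can have nonzero signature. Locally symmetric metrics of noncompact type, and metrics with curvature close enough to $-1$, have $\cR\leq 0$. By our Main Theorem, Ville's inequality is false for $-100\leq K\leq -1$.

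\subsection{Example: K\"ahler surfaces.} Negatively curved K\"ahler surfaces which are not locally symmetric were first found by Mostow and Siu \cite{MS}, and many more were produced by Stover and Toledo \cite{ST}. A negatively curved K\"ahler surface has ample cotangent bundle, so $c_1^2>c_2$. It also satisfies $c_1^2\leq 3c_2$, by Miyaoka \cite{Miy} and Yau \cite{Y}. Since $c_2=\chi$ and $c_1^2=2\chi+3\sigma$, once again $3|\sigma|\leq \chi$.

\subsection{Example: aspherical manifolds.} For closed aspherical $4$-manifolds the expected inequality is $|\sigma|\leq\chi$; see \cite{JK, Ed} for this circle of questions. Capovilla \cite{Ca} has announced aspherical examples with $\chi=\sigma>0$. We know of no earlier example with $\chi<3|\sigma|$ that carries a metric of nonpositive curvature.

\subsection{Example: exotic smooth structures.} Aravinda and Farrell \cite{AF} used superrigidity to find closed negatively curved smooth manifolds having no metric with $\cR\leq 0$. Their manifolds are high-dimensional, and are homeomorphic to locally symmetric spaces. The obstruction therefore lies in the smooth structure, and is not visible in the fundamental group.

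\subsection{Example: metrics on tubes.} The idea of absorbing a cone angle into a wide tube is due to Gromov and Thurston \cite{GT}, in the real hyperbolic setting. There the rotations about the singular locus are isometries, and this is not so in our situation. Warped metrics around a totally real plane in $\CH$ were studied by Minemyer \cite{Min}, following Belegradek \cite{Be}, in order to construct cusps. Near $\Sigma$ we use a metric of the kind Anderson \cite{An} put on vector bundles. A slow transition from real to complex hyperbolic geometry appears, around a point, in work of Farrell and Jones \cite{FJ2}.

\section{Special metrics on $\CH/c$.}

Normalize the complex hyperbolic plane $\CH$ to have sectional curvatures in $[-4,-1]$. Let $J$ be its complex structure and let $c$ be complex conjugation. The fixed set of $c$ is a totally geodesic plane $\RH$ of curvature $-1$. Each isometry of $\RH$ extends uniquely to a holomorphic isometry of $\CH$, and the extension commutes with $c$. If $U$ is the unit tangent bundle of $\RH$, then $(r,v)\mapsto \exp(rJv)$ identifies $(0,\infty)\times U$ with $\CH-\RH$, and $c$ acts by $v\mapsto -v$.

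Thus $W:=\CH/c$ is a plane bundle over $\RH$, with radial coordinate $r$ and unit circle bundle $U/\{\pm1\}$. We give $W$ the smooth structure of this plane bundle. This section is devoted to proving:

\begin{Thm}\label{thm:tube}
For every $\epsilon>0$ there are a number $R$ and a smooth $\Isom(\RH)$-invariant Riemannian metric on $W$ which agrees with the complex hyperbolic metric on $\{r\geq R\}$, and which satisfies $-5\leq K\leq -1/20$ and $\cR\leq\epsilon$ everywhere.
\end{Thm}

The proof has four steps.

\vskip 10pt

\noindent{\bf Step 1: The curvature of invariant metrics.}

\vskip 5pt

Orient $\RH$, and let $v^\perp$ be the rotation of $v$ by a right angle. On $U$, let $X_1$ and $X_2$ be the horizontal lifts of $v$ and $v^\perp$, and let $X_3$ generate the rotation of the fibers. Then
$$[X_2,X_3]=X_1,\qquad [X_3,X_1]=X_2,\qquad [X_1,X_2]=-X_3.$$
Given positive functions $a_1,a_2,a_3$ of $r$, consider the metric on $(0,\infty)\times U$ for which
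$$e_0=\partial_r,\qquad e_i=X_i/a_i\quad (i=1,2,3)$$
is an orthonormal frame. The isometries of $\RH$ and the involution $c$ preserve each $X_i$ up to sign. So this metric descends to an $\Isom(\RH)$-invariant metric on $W-\RH$.

Along the geodesic $\exp(rJv)$ in $\CH$, the fields $X_1,X_2,X_3$ are the Jacobi fields with initial conditions $(v,0)$, $(v^\perp,0)$ and $(0,Jv^\perp)$. Hence the complex hyperbolic metric is of the above form, with
\begin{equation}\label{eq:CH}
(a_1,a_2,a_3)=(\cosh 2r,\ \cosh r,\ \sinh r).
\end{equation}

From now on $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. We set
$$h_i=\frac{a_i'}{a_i},\qquad \lambda_1=\frac{a_1}{a_2a_3},\quad \lambda_2=\frac{a_2}{a_3a_1},\quad \lambda_3=-\frac{a_3}{a_1a_2},\qquad \mu_i=\frac{\lambda_j+\lambda_k-\lambda_i}{2}.$$

\begin{lemma}\label{lem:curv}
The operator $-\cR$ preserves the three planes spanned by $e_0\wedge e_i$ and $e_j\wedge e_k$. Its matrix on the $i$-th plane is
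$$B_i=\begin{pmatrix} h_i'+h_i^2 & m_i\\ m_i & h_jh_k+\mu_j\mu_k-\lambda_i\mu_i\end{pmatrix},
\qquad m_i=(h_k-h_i)\mu_j+(h_j-h_i)\mu_k.$$
\end{lemma}

\begin{proof}
On a level set of $r$ we have $[e_j,e_k]=\lambda_ie_i$. As in \cite{Mil}, the Koszul formula shows that the induced connection $\bar\nabla$ acts on the frame by $\bar\nabla_{e_i}=\mu_i\, e_i\times(\cdot)$, where $\times$ is the cross product. Its curvature on the pair $(e_j,e_k)$ is therefore $(\mu_j\mu_k-\lambda_i\mu_i)\,e_i\times(\cdot)$. So the curvature operator of the level set is diagonal, with eigenvalue $\lambda_i\mu_i-\mu_j\mu_k$ on $e_j\wedge e_k$.

The shape operator $S=\nabla e_0$ is given by $Se_i=h_ie_i$. The Gauss equation now shows that the part of $-\cR$ tangent to the level set is diagonal, with the stated lower right entries. The $e_i$ are parallel along the radial geodesics, so the Riccati equation shows that the radial part is $S'+S^2$. This gives the upper left entries. Finally, by the Codazzi equation, the mixed entries are the components of
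$$(\bar\nabla_{e_j}S)e_k-(\bar\nabla_{e_k}S)e_j=(h_k-h_i)\mu_j\,e_i+(h_j-h_i)\mu_k\,e_i=m_ie_i. \qedhere$$
\end{proof}

As a check, the functions \eqref{eq:CH} give $(\mu_1,\mu_2,\mu_3)=(-\tanh 2r,\tanh r,\coth r)$, and then $B_1=\left(\begin{smallmatrix}4&-2\\-2&4\end{smallmatrix}\right)$ and $B_2=B_3=\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$. This is indeed the curvature of $\CH$.

\vskip 10pt

\noindent{\bf Step 2: A metric near the zero section.}

\vskip 5pt

\begin{lemma}\label{lem:core}
The functions
\begin{equation}\label{eq:core}
(a_1,a_2,a_3)=(3\cosh r,\ 3\cosh r,\ 2\sinh r)
\end{equation}
define a smooth metric on all of $W$, and this metric satisfies $-2\leq \cR\leq -1/20$.
\end{lemma}

\begin{proof}
Let $t$ be the angle from a local unit vector field on $\RH$ to $v$. The $1$-form dual to $X_3$ is $dt+\eta$, where $\eta$ is a $1$-form on the base. On $U/\{\pm1\}$ the angle $t$ has period $\pi$, so $(r,\vartheta)$ with $\vartheta=2t$ are polar coordinates on the fibers of $W$. The metric reads
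$$9\cosh^2 r\; g_{\RH}+dr^2+\sinh^2r\,(d\vartheta+2\eta)^2,$$
which is smooth and positive definite across $r=0$.

For $r>0$, put
$$\nu=\frac{\sinh r}{9\cosh^2r}\leq\frac1{18},\qquad m=\frac{1}{9\cosh^3 r}\leq \frac19 .$$
We have $h_1=h_2=\tanh r$ and $h_3=\coth r$. Also $\lambda_1=\lambda_2=1/(2\sinh r)$ and $\lambda_3=-2\nu$, so that $\mu_1=\mu_2=-\nu$ and $\mu_3=\lambda_1+\nu$. Lemma \ref{lem:curv} gives
$$B_1=B_2=\begin{pmatrix}1&-m\\-m&1-\nu^2\end{pmatrix},\qquad
B_3=\begin{pmatrix}1&2m\\2m&\tanh^2r+\frac{1}{9\cosh^2r}+3\nu^2\end{pmatrix}.$$
In each block the lower right entry lies in $[\frac19,\frac{10}{9}]$, and the off-diagonal entry has absolute value at most $\frac29$. Since
$$\Big(1-\frac1{20}\Big)\Big(\frac19-\frac1{20}\Big)=\frac{209}{3600}>\frac4{81},$$
all eigenvalues exceed $1/20$. They are less than $2$, because the absolute row sums are. The bounds extend to $r=0$ by continuity.
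\end{proof}

\vskip 5pt

\noindent{\bf Step 3: A path from real to complex hyperbolic curvature.}

\vskip 5pt

For large $r$ the metric \eqref{eq:core} has almost constant curvature, so we must find a way from there to the curvature of $\CH$. For real parameters $h$ and $\ell$, substitute into Lemma \ref{lem:curv} the nine numbers
\begin{equation}\label{eq:model}
(h_1,h_2,h_3)=(h,1,1),\qquad h_1'=h_2'=h_3'=0,\qquad (\lambda_1,\lambda_2,\lambda_3)=(2\ell,0,0).
\end{equation}
Then $(\mu_1,\mu_2,\mu_3)=(-\ell,\ell,\ell)$, and we get an operator $\cR_{h,\ell}$ whose negative has blocks
$$B_1=\begin{pmatrix}h^2&-2(h-1)\ell\\-2(h-1)\ell&1+3\ell^2\end{pmatrix},\qquad
B_2=B_3=\begin{pmatrix}1&(h-1)\ell\\(h-1)\ell&h-\ell^2\end{pmatrix}.$$
Let $\Pi=\big([1,2]\times\{0\}\big)\cup\big(\{2\}\times[0,1]\big)$.

\begin{lemma}\label{lem:path}
If $(h,\ell)\in\Pi$, then $\cR_{h,\ell}\leq0$, and the sectional curvatures of $\cR_{h,\ell}$ lie in $[-4,-1]$.
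\end{lemma}

\begin{proof}
If $\ell=0$, the blocks are diagonal with entries in $[1,4]$. So let $h=2$. The diagonal entries are positive, $\det B_1=4+8\ell^2$, and $\det B_2=2-2\ell^2\geq 0$. Hence $\cR_{2,\ell}\leq 0$.

For the sectional curvatures we use Thorpe's trick \cite{Th}. A decomposable $2$-vector $\sum (x_i\,e_0\wedge e_i+y_i\,e_j\wedge e_k)$ satisfies $\sum x_iy_i=0$. So the sectional curvatures are unchanged if one number is added to the off-diagonal entries of all three blocks. After adding $-\ell$, we have
$$B_1-I=3\begin{pmatrix}1&-\ell\\-\ell&\ell^2\end{pmatrix},\qquad B_2-I=\begin{pmatrix}0&0\\0&1-\ell^2\end{pmatrix}.$$
After adding $2\ell$ instead, we have
$$4I-B_1=\begin{pmatrix}0&0\\0&3-3\ell^2\end{pmatrix},\qquad 4I-B_2=\begin{pmatrix}3&-3\ell\\-3\ell&2+\ell^2\end{pmatrix}.$$
All four matrices are positive semidefinite for $0\leq\ell\leq1$.
\end{proof}

The entries in Lemma \ref{lem:curv} are polynomials in the numbers $h_i,h_i',\lambda_i$, and $\Pi$ is compact. We can therefore fix $\delta>0$, depending on $\epsilon$, with the following property:
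\begin{itemize}
\item[$(*)$] if at some radius the nine numbers $h_i,h_i',\lambda_i$ are within $2\delta$ of the values \eqref{eq:model} for some $(h,\ell)\in \Pi$, then $-5\leq K\leq -1/2$ and $\cR\leq\epsilon$ at that radius.
\end{itemize}

\vskip 10pt

\noindent{\bf Step 4: Interpolating between the two metrics.}

\vskip 5pt

The function $a_1$ has to pass from growth $e^r$ to growth $e^{2r}$, and then make up the lost ground. We allow it to grow slightly faster than $e^{2r}$ for a long time. Choose a smooth function $\varphi$ on $[0,\infty)$ such that
\begin{itemize}
\item $\varphi(s)=s$ on $[0,2]$, and $1\leq\varphi'\leq2$ on $[2,3]$,
\item $2\leq\varphi'\leq2+\delta$ on $[3,\infty)$, and $\varphi(s)=2s$ for all $s\geq s_0$, where $s_0>3$.
\end{itemize}
To achieve the second condition, let $\varphi'-2$ be a low bump function on $(3,\infty)$ with integral $6-\varphi(3)$. Note that $s\leq\varphi(s)\leq 2s$ everywhere, and that $\varphi(s)-2s\leq-1$ on $[1,3]$. Choose also a smooth $\psi:[0,\infty)\to[0,1]$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$.

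Write the logarithms of the functions \eqref{eq:core} as $(r+p_1^0,\ r+p_2^0,\ r+p_3^0)$, and those of the functions \eqref{eq:CH} as $(2r+p_1^1,\ r+p_2^1,\ r+p_3^1)$. As $r\to\infty$, the six functions $p_i^0,p_i^1$ converge, and their first and second derivatives tend to zero. Each $p_i^1$ tends to $-\log2$. For a large number $T$, put $s=r/T$ and $p_i=(1-\psi(s))p_i^0+\psi(s)p_i^1$, and define
$$\log a_1=T\varphi(s)+p_1,\qquad \log a_2=r+p_2,\qquad \log a_3=r+p_3.$$
For $r\leq T$ this is the metric \eqref{eq:core}, to which Lemma \ref{lem:core} applies. For $r\geq R:=s_0T$ it is the complex hyperbolic metric.

It remains to estimate the curvature for $r\geq T$. Let $o(1)$ denote quantities that tend to zero as $T\to\infty$, uniformly in $r\geq T$. In this range the $p_i$ are bounded independently of $T\geq1$, and $p_i',p_i''=o(1)$. Therefore
$$h_1=\varphi'(s)+o(1),\qquad h_2,h_3=1+o(1),\qquad h_i'=o(1).$$
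Since $a_2/a_3$ and $a_3/a_2$ are bounded, and $T\varphi(s)\geq T$, we also have $\lambda_2,\lambda_3=o(1)$. Finally,
$$\lambda_1=e^{T(\varphi(s)-2s)}\,e^{p_1-p_2-p_3}.$$
If $1\leq s\leq 3$, then $\lambda_1=o(1)$, and we compare with the point $(\varphi'(s),0)\in\Pi$. If $s\geq3$, then $e^{p_1-p_2-p_3}=2+o(1)$, and we compare with the point $(2,e^{T(\varphi(s)-2s)})\in\Pi$. In both cases the nine numbers are within $\delta+o(1)$ of the values \eqref{eq:model}. So $(*)$ applies once $T$ is large, and Theorem \ref{thm:tube} follows.

\section{Constructing the manifold.}

We now prove the Main Theorem. Fix $\epsilon>0$, let $R$ be given by Theorem \ref{thm:tube}, and fix any $R'>R$.

Realize $\CH$ as the space of negative lines for the Hermitian form
$$|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2,$$
so that $c$ is conjugation of the coordinates. Let $\Lambda$ be the group of matrices of determinant one, with entries in $\mZ[e^{i\pi/4}]$, which preserve this form. The Galois conjugate form is definite, so $\Lambda$ is a cocompact lattice in $SU(2,1)$ \cite{BHC}. It contains no nontrivial scalars, so it acts faithfully on $\CH$. For a prime $p$, let $\Lambda(p)$ be the normal subgroup of matrices congruent to the identity modulo $p$. It has finite index in $\Lambda$, and is normalized by $c$.

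By cocompactness, the elements of $\Lambda$ that move some point by at most $4R'$ form finitely many conjugacy classes. A nontrivial element lies in $\Lambda(p)$ for only finitely many $p$. So we can choose $p$ such that each nontrivial element of $\Gamma:=\Lambda(p)$ moves every point by more than $4R'$. Then $M:=\Gamma\backslash\CH$ is a closed complex hyperbolic surface, and in particular is projective. The map $c$ induces an antiholomorphic involution of $M$, still denoted $c$. Let $\Sigma$ be its fixed set, which contains the image of $\RH$.

\vskip 10pt

\noindent{\bf Fact 1:} The set $\Sigma$ is a nonempty closed totally geodesic surface of curvature $-1$, possibly disconnected. Its preimage in $\CH$ is a union of translates of $\RH$ by holomorphic isometries, and these planes have pairwise disjoint $R'$-neighborhoods.

\vskip 10pt

Indeed, the preimage of $\Sigma$ is the union of the fixed sets of the elements $c'\in\Gamma c$. If $c'$ has a fixed point, then so does $c'^2\in\Gamma$, and hence $c'$ is an involution. Every antiholomorphic isometric involution of $\CH$ is conjugate to $c$ by a holomorphic isometry, so its fixed set is a translate of $\RH$. Now suppose that distinct elements $c',c''\in\Gamma c$ fix points $x',x''$. The nontrivial element $c''c'\in\Gamma$ moves $x'$ by at most $2d(x',x'')$, so $d(x',x'')>2R'$.

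We define $N:=M/c$. The involution $c$ preserves the orientation of $M$, and we orient $N$ so that the projection $\varpi:M\to N$ has degree $2$. By {\bf Fact 1}, the $R'$-neighborhood of each component of $\varpi(\Sigma)$ is the quotient of $\{r<R'\}\subset W$ by a torsion-free cocompact lattice in $\Isom(\RH)$. The metric of Theorem \ref{thm:tube} descends to each of these neighborhoods. It agrees with the complex hyperbolic metric for $r\geq R$, so it extends over the rest of $N$. This gives:

\vskip 10pt

\noindent{\bf Fact 2:} $N$ is a closed oriented smooth $4$-manifold, and has a Riemannian metric with $-5\leq K\leq-1/20$ and $\cR\leq\epsilon$.

\vskip 10pt

The next formulas are standard in the topology of real algebraic surfaces. Since everything depends on the signs, we include the derivation.

\vskip 10pt

\noindent{\bf Fact 3:} We have $2\chi(N)=\chi(M)+\chi(\Sigma)$ and $2\sigma(N)=\sigma(M)-\chi(\Sigma)$.

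\vskip 10pt

The first formula is obtained by counting cells. For the second, decompose $H^2(M;\mR)=H^+\oplus H^-$ into self-dual and anti-self-dual harmonic forms. Both summands are preserved by $c^*$; call the traces $t^+$ and $t^-$. The map $\varpi^*$ identifies $H^2(N;\mR)$ with the $c^*$-invariant part of $H^2(M;\mR)$, and it doubles the intersection form. Hence
$$2\sigma(N)=\sigma(M)+t^+-t^-.$$
Now $c^*$ interchanges $H^{p,q}$ and $H^{q,p}$, and it sends the K\"ahler form $\omega$ to $-\omega$. Since $H^+\otimes\mC=\mC\omega\oplus H^{2,0}\oplus H^{0,2}$, we get $t^+=-1$. For the same reason, $c^*$ has trace zero on $H^1$ and on $H^3$. The Lefschetz formula then reads $\chi(\Sigma)=2+t^++t^-$. So $t^-=\chi(\Sigma)-1$, and $t^+-t^-=-\chi(\Sigma)$ as required.

\vskip 10pt

By Hirzebruch proportionality $\chi(M)=3\sigma(M)>0$, and by Gauss--Bonnet $\chi(\Sigma)<0$. So {\bf Fact 3} yields
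\begin{equation}\label{eq:BMY}
\sigma(N)>0\qquad\text{and}\qquad 3\sigma(N)-\chi(N)=-2\chi(\Sigma)>0.
\end{equation}
We have now established properties (1) and (2).

The $R'$-neighborhood of $\Sigma$ in $M$ has volume $|\chi(\Sigma)|\,V(R')$, for a universal function $V$ tending to infinity. The volume of $M$ is a universal multiple of $\chi(M)$. Hence $\chi(\Sigma)/\chi(M)\to0$ as $R'\to\infty$, and the ratio $\chi(N)/\sigma(N)$ tends to $3$ from below. In particular, it takes infinitely many values. As $\chi/|\sigma|$ is a homotopy invariant which is unchanged in finite covers, our manifolds fall into infinitely many commensurability classes.

Properties (3) and (4) will be deduced from the following obstruction, in which the target may have any dimension.

\vskip 10pt

\noindent{\bf Assertion:} Let $X$ be a connected smooth complex projective surface, and let $c$ be an antiholomorphic involution of $X$ having a fixed point. Let $Y$ be a closed Riemannian manifold with $\cR\leq0$. Then every continuous map $F:X\to Y$ with $F\circ c=F$ satisfies
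$$\langle F^*p_1(Y),[X]\rangle\leq0.$$

\vskip 10pt

We postpone the proof to the end of the section, and turn to property (3). Let $N'\to N$ be a connected finite cover, and let $X=M\times_NN'$. This is a finite unbranched cover of $M$, hence a projective surface. The map $(x,y)\mapsto(c(x),y)$ is an antiholomorphic involution of $X$, with quotient $N'$ and with nonempty fixed set. Each component of $X$ maps onto $N'$, and the branch points have a single preimage, so $X$ is connected.

Suppose that $\pi_1(N')\cong\pi_1(Y)$, where $Y$ is closed and has $\cR\leq0$. Both manifolds are aspherical, so there is a homotopy equivalence $N'\to Y$. Thus $Y$ is a $4$-manifold, which we orient so that this map has degree one. Then $\sigma(Y)=\sigma(N')>0$ by \eqref{eq:BMY}. The composition $F:X\to N'\to Y$ is invariant under the involution and has degree $2$. By the signature theorem, $\langle F^*p_1(Y),[X]\rangle=6\sigma(Y)>0$. This contradicts the {\bf Assertion}, and proves property (3).

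\vskip 10pt

\noindent{\bf Fact 4:} Let $Z$ be a closed connected topological manifold of dimension $n\geq5$, containing an open set homeomorphic to $N\times\mR^{n-4}$. Then $Z$ is not homotopy equivalent to a closed Riemannian manifold $Y$ with $\cR\leq0$.

\vskip 10pt

Farrell and Jones \cite{FJ1} proved that a closed manifold of dimension $\geq5$ which is homotopy equivalent to a closed nonpositively curved Riemannian manifold is homeomorphic to it. So such a $Y$ would contain an open set homeomorphic to $N\times\mR^{n-4}$. Rational Pontrjagin classes are topological invariants \cite{No}, so $p_1(Y)$ restricts rationally to $p_1(N)$ on $N\times\{0\}$. The composition $F:M\to N\to Y$ then has $\langle F^*p_1(Y),[M]\rangle=6\sigma(N)>0$, again contradicting the {\bf Assertion}.

Property (4) follows from {\bf Fact 4} when $\dim P>0$, and from property (3) otherwise. For Corollary \ref{cor:all} we use the hyperbolized mapping torus, which is built from Ontaneda's Riemannian hyperbolization \cite{On}; see Lafont and Ruffoni \cite[Section 5]{LR}. Given a closed negatively curved Riemannian manifold $Q$, this construction yields a closed negatively curved Riemannian manifold containing $Q$ as a two-sided hypersurface. Applying it $n-4$ times, starting from $N$, we obtain for each $n\geq5$ a negatively curved $n$-manifold to which {\bf Fact 4} applies.

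\vskip 20pt

It remains to prove the {\bf Assertion}. Choose a K\"ahler form $\omega_0$ on $X$ with integral class, and put $\omega=\omega_0-c^*\omega_0$. This is again a K\"ahler form with integral class. It satisfies $c^*\omega=-\omega$, so $c$ is an isometry of the associated metric.

\vskip 10pt

\noindent{\bf Fact 5:} The map $F$ is homotopic to a smooth map $u$ with $u\circ c=u$, such that the pulled-back Levi-Civita connection $\nabla$ on $u^*TY$ has curvature of type $(1,1)$.

\vskip 10pt

Embed $Y$ in a Euclidean space. Approximate $F$ uniformly by a smooth map $F_1$, and project $\frac12(F_1+F_1\circ c)$ back to $Y$. This gives a smooth $c$-invariant map homotopic to $F$. Since $Y$ has nonpositive sectional curvature, the harmonic map heat flow starting from this map exists for all time, and subconverges to a harmonic map $u$ in the same homotopy class \cite{ES}. Solutions of the flow are unique and $c$ is an isometry, so $u\circ c=u$.

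We now use the theorem of Siu and Sampson \cite{Si, Sa}; see also \cite{CT}. It concerns a harmonic map $u$ from a compact K\"ahler manifold to a Riemannian manifold satisfying $\langle\cR\xi,\bar\xi\rangle\leq0$ for all decomposable complex $2$-vectors $\xi$. The conclusion is that $u$ is pluriharmonic, and that
$$\langle\cR\xi,\bar\xi\rangle=0\quad\text{for}\quad \xi=du(Z_1)\wedge du(Z_2),\qquad Z_1,Z_2\in T^{1,0}X.$$
In our case $\cR$ is semidefinite, so this forces $\cR\xi=0$. In other words, the curvature of $\nabla$ has no $(2,0)$-part. Being real, it has no $(0,2)$-part either, and {\bf Fact 5} follows.

\vskip 10pt

Consequently $\nabla^{0,1}$ is a holomorphic structure on $E:=u^*TY\otimes\mC$ (see \cite[Chapter I]{Ko}). The complex bilinear extension $b$ of the metric of $Y$ is parallel, and hence holomorphic. Since $E$ is the complexification of a real bundle, $c_1(E)$ vanishes rationally. Recall that the {\it slope} of a nonzero torsion-free coherent sheaf $D$ is $\langle c_1(D)\cup[\omega],[X]\rangle/\operatorname{rank}D$. The sheaf is {\it semistable} if none of its nonzero coherent subsheaves has larger slope.

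\vskip 10pt

\noindent{\bf Fact 6:} The bundle $E$ is semistable.

\vskip 10pt

Since $u\circ c=u$, the fibers $E_x$ and $E_{c(x)}$ are both equal to $T_{u(x)}Y\otimes\mC$. To a local section $s$ we can therefore associate the local section
$$s^\dagger(x)=\overline{s(c(x))}.$$
The connection $\nabla$ is real and $c$-invariant, and $c$ is antiholomorphic. So $s^\dagger$ is holomorphic whenever $s$ is. We obtain an involution $D\mapsto D^\dagger$ on the coherent subsheaves of $E$, which preserves inclusions and ranks. We have $\det D^\dagger\cong\overline{c^*\det D}$, and so $c_1(D^\dagger)=-c^*c_1(D)$. As $c^*\omega=-\omega$ and $c$ preserves the orientation, the involution also preserves slopes.

Suppose that $E$ is not semistable. Let $D\subset E$ be the maximal destabilizing subsheaf, that is, the unique subsheaf of maximal slope which contains all other subsheaves of that slope \cite[Sections 1.3 and 1.6]{HL}. It is semistable and has positive slope. Moreover $E/D$ is torsion-free, so $D$ is a subbundle of $E$ outside a finite set. By uniqueness, $D^\dagger=D$.

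The form $b$ defines a homomorphism $D\to D^*$. Its source is semistable of positive slope, and its target is semistable of negative slope, so it is zero. Thus $b$ vanishes identically on $D$.

The fixed set of $c$ is a nonempty real surface, so it contains a point $x$ near which $D$ is a subbundle. Since $D^\dagger=D$, the fiber $D_x\subset T_{u(x)}Y\otimes\mC$ is invariant under complex conjugation. It therefore contains a nonzero real vector $w$. But then $b(w,w)=|w|^2>0$. This contradiction proves {\bf Fact 6}.

\vskip 10pt

Bogomolov's inequality (\cite{Bo}, \cite[Theorem 3.4.1]{HL}) says that a semistable bundle of rank $n$ on a smooth complex projective surface satisfies $2n\,c_2-(n-1)c_1^2\geq0$. For $E$ this gives $\langle c_2(E),[X]\rangle\geq0$. Since $F^*p_1(Y)=p_1(u^*TY)=-c_2(E)$, the {\bf Assertion} follows. The proofs of the Main Theorem and of Corollary \ref{cor:all} are now complete.

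\section{Concluding remarks.}

We end with three problems that our arguments do not settle. Our tubes have to be wide, so the ratios $\chi/\sigma$ that we obtain are only slightly less than $3$. A negatively curved example with $\chi/|\sigma|<3/2$ would have no Einstein metric, by the Hitchin--Thorpe inequality.

\vskip 10pt

\noindent{\bf Question:} What is the infimum of $\chi/|\sigma|$ over closed negatively curved Riemannian $4$-manifolds? Is the infimum smaller for locally CAT($-1$)-manifolds?

\vskip 10pt

Davis, Okun and Zheng \cite[Question A]{DOZ} discuss the converse of the smoothing problem of \cite{DJL}: when can a nonpositively curved Riemannian metric be traded for a piecewise Euclidean one? This is possible for real hyperbolic manifolds \cite{CDM}, for the Gromov--Thurston manifolds \cite{DOZ}, and for at least one complex hyperbolic surface \cite{Pa}. Along a face of codimension two, a polyhedral locally CAT(0)-metric on a manifold behaves like a metric with $\cR\leq0$. This makes $N$ a natural candidate for a negative answer, but our obstruction applies only to smooth metrics.

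\vskip 10pt

\noindent{\bf Question:} Does $N$ support a piecewise Euclidean locally CAT(0)-metric?

\vskip 10pt

Finally, the Siu--Sampson theorem only requires nonpositive complex sectional curvature, that is, $\langle\cR\xi,\bar\xi\rangle\leq0$ for decomposable complex $\xi$. We used the stronger hypothesis $\cR\leq0$ exactly once, in {\bf Fact 5}, to pass from $\langle\cR\xi,\bar\xi\rangle=0$ to $\cR\xi=0$.

\vskip 10pt

\noindent{\bf Question:} Does $N$ support a Riemannian metric of nonpositive complex sectional curvature?

\end{document}
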